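# The SYZ conjecture for singular symplectic varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nef line bundle on a primitive symplectic variety is semiample. In particular, the hyperkähler SYZ conjecture holds with no restriction on the singularities or on $b_2$. Consequently, in each dimension there are only finitely many locally trivial deformation types of primitive symplectic varieties with $b_2\ge5$. The main tool extends Menet's hyperkähler rotation of orbifolds to arbitrary symplectic singularities, when the rotated Kähler class is rational.

## 1. Introduction

A *primitive symplectic variety* [BL] is a normal compact Kähler space $X$ with $H^1(X,\mathcal O_X)=0$, such that $H^0(X_{\rm reg},\Omega^2)$ is spanned by a symplectic form $\sigma$ that extends holomorphically to a resolution. Examples are irreducible hyperkähler manifolds, the irreducible symplectic orbifolds of [Me], and the symplectic factors in the singular Beauville–Bogomolov decomposition.

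Let $q$ be the Beauville–Bogomolov–Fujiki form. The SYZ conjecture predicts that a nef line bundle $L$ with $c_1(L)\ne0$ and $q(L)=0$ defines a Lagrangian fibration.

**Previous results.** For smooth $X$, the conjecture was proved in 2026 by Engel–Mauri [EM], using work of Li and Blum–Liu, and independently by OpenAI [OAI]. For singular $X$, it was known in cases that reduce to the smooth one and for particular deformation types, such as moduli spaces of sheaves on K3 surfaces [OO] and Nikulin-type orbifolds [Nn].

Engel, Filipazzi, Greer, Mauri and Svaldi proved that Lagrangian-fibred primitive symplectic varieties of fixed dimension form finitely many locally trivial deformation types [EFGMS, Theorem B]. Finiteness for $b_2\ge5$ was therefore known for manifolds, and conditional on the SYZ conjecture in general.

**New results.**

**Theorem A.** *Let $X$ be a primitive symplectic variety of dimension $2n$. Let $L$ be a nef line bundle with $0\neq c_1(L)\in H^2(X,\mathbb R)$ and $q(L)=0$. Then $L$ is semiample and defines a Lagrangian fibration onto a projective variety of dimension $n$.*

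**Corollary B.**

1. *Every nef line bundle on a primitive symplectic variety is semiample.*
2. *In each dimension there are finitely many locally trivial deformation types of primitive symplectic varieties with $b_2\ge5$. In particular, $b_2$ is bounded in each dimension.*

**Method.** A Kähler class on $X$ determines a hyperkähler structure $(g,I,J,K)$ on $X_{\rm reg}$. The key step in Menet's Torelli theorem [Me] is that, on an orbifold, the rotated complex structures extend across the singular set. His proof uses orbifold charts, and Bakker–Lehn [BL] had to avoid rotation for general singularities. Both proofs of the smooth SYZ conjecture depend on rotation. We prove the following extension of Menet's construction.

**Theorem C.** *Let $X$ be a primitive symplectic variety with Kähler class $\alpha$. Let $(g,I,J,K)$ be the associated structure, with $\sigma=\omega_J+i\omega_K$. Suppose that $\operatorname{Im}[\sigma]=2\pi h$ with $h$ integral. Then there are a projective primitive symplectic variety $Y$ and a homeomorphism $X\to Y$ that restricts to a biholomorphism $(X_{\rm reg},K)\to Y_{\rm reg}$. Moreover:*

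- *$h$ is the class of an ample line bundle on $Y$;*
- *$H^{2,0}(Y)$ is spanned by $\alpha+i\operatorname{Re}[\sigma]$;*
- *$\omega_K$ extends to a current in $2\pi h$ that has bounded potentials and dominates a Kähler form.*

Rotating tori out of a maximal degeneration is the strategy of [GW, HM, EM, OAI]. Theorem C only rotates towards projective varieties, so we run this strategy backwards. We collapse the metric on a small deformation of $X$, rotate each metric, and show that the resulting varieties lie in one maximal degeneration. A Monge–Ampère envelope argument (Proposition 4.1) then finds almost flat cylinders in these singular varieties, and the cylinders contain the required tori.

Two inputs are preprints. The theorem of Guo–Song–Sturm stated in §2 is used for Theorem C, and hence for Theorem A. The theorem of [EFGMS] is used only for Corollary B(2). We use neither the smooth SYZ theorem nor a global Torelli theorem.

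## 2. Background

Write $N=2n=\dim X$, $M=X_{\rm reg}$, $\Sigma=X\setminus M$ and $\Lambda=H^2(X,\mathbb Z)/\text{torsion}$.

**Hodge theory [BL].** The variety $X$ has canonical singularities and trivial canonical bundle. The Hodge structure on $H^2(X)$ is pure, with $H^{2,0}=\mathbb C\sigma$. The form $q$ has signature $(3,b_2-3)$ and satisfies the Fujiki relation $a^N=c_Xq(a)^n$, with $c_X>0$.

The *period plane* $P=\langle\operatorname{Re}\sigma,\operatorname{Im}\sigma\rangle$ is positive, and $P^\perp=H^{1,1}(X,\mathbb R)$. On $P^\perp$, the form $q(a)$ is a positive multiple of $a^2(\sigma\bar\sigma)^{n-1}$. Small locally trivial deformations of $X$ are primitive symplectic and are parametrized by the nearby positive planes (local Torelli). If some rational $(1,1)$-class has $q>0$, then $X$ is projective.

If $q(\ell)=0$, the Fujiki relation gives
$$\ell^n a^n=c'_X\,q(\ell,a)^n,\qquad \ell^{n+1}a^{n-1}=0,\qquad c_X'>0. \tag{1}$$

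The restriction $H^2(X,\mathbb R)\to H^2(M,\mathbb R)$ is injective. Indeed, a class $a$ in the kernel pulls back to a combination of exceptional divisors on a resolution. Thus $ab^{N-1}=0$ for all $b\in H^2(X)$, and $a=0$ by the Fujiki relation.

**Semiampleness.** On a compact Kähler space with canonical singularities and trivial canonical bundle, a nef line bundle whose Kodaira dimension equals its numerical dimension is semiample. This is the Kähler form of Kawamata's theorem [Nk, Theorem 5.5], [Fn, Theorem 4.8]. By (1), the bundle in Theorem A has numerical dimension $n$. It therefore suffices to prove $\kappa(L)\ge n$.

**The metric.** Each Kähler class $\alpha$ contains a unique Ricci-flat current $\omega_I$ with bounded potentials. It is a smooth Kähler metric $g$ on $M$ [EGZ, Pa], and $\sigma$ is parallel [CGGN, Theorem A].

Write $\operatorname{Re}\sigma=g(J\cdot,\cdot)$. The form $\sigma(J^2\cdot,\cdot)$ is parallel of type $(2,0)$, so $J^2$ is scalar. Scale $\sigma$ so that $q(\operatorname{Re}\sigma)=q(\alpha)$. Comparing volumes gives $J^2=-1$. This defines the hyperkähler structure. The form $\sigma_K=\omega_I+i\omega_J$ is holomorphic symplectic for $K$.

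**Theorem 2.1** ([GSS, Theorem 1.1 and Corollaries 1.1, 1.2], building on [Sz]). *The metric completion of $(M,g)$ is a compact noncollapsed $\mathrm{RCD}(0,2N)$ space. The identity of $M$ extends to a homeomorphism of this space with $X$. Its metric regular set is $M$, and $\Sigma$ has Hausdorff dimension at most $2N-4$.*

We use the following facts about noncollapsed RCD spaces [DG]. Volume is continuous under Gromov–Hausdorff convergence. The volume density $\theta\le1$ is lower semicontinuous and equals $1$ exactly at regular points. Tangent cones are metric cones. The points at which no tangent cone splits off $\mathbb R^{i+1}$ form a set of dimension at most $i$.

## 3. Proof of Theorem C

We adapt the peak section method of Donaldson–Sun [DS] to $(M,K)$, for which no complex compactification is known in advance.

### 3.1. The size of the singular region

Let $\rho(x)$ be the supremum of the $r\le1$ such that $B(x,r)\subset M$ and $|\mathrm{Rm}|\le r^{-2}$ on $B(x,r)$. Put $\rho=0$ on $\Sigma$.

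**Lemma 3.1.** *The regular set of every tangent cone of $X$ is an open hyperkähler manifold, on which the convergence is smooth. Its complement has dimension at most $2N-4$. Moreover, $\operatorname{vol}\{\rho<r\}\le Cr^{7/2}$.*

*Proof.* Call an open set $O\subset X$ *admissible* if $\theta\le1-\delta$ on $O\cap\Sigma$ for some $\delta>0$. A *blow-up in $O$* is a pointed limit of $(X,r_j^{-1}d,x_j)$, where $r_j\to0$ and $x_j$ converges in $O$. Tangent cones of blow-ups are blow-ups.

Suppose $O$ is admissible. Near a regular point of a blow-up, volume convergence and Bishop–Gromov show that the approximating balls have density greater than $1-\delta$ everywhere. They therefore lie in $M$. Anderson's $\varepsilon$-regularity theorem [An] gives smooth convergence there, including convergence of the parallel tensors $I,J,K$.

Let $p\in O\cap\Sigma$. Taking iterated tangent cones at singular points gives a blow-up $\mathbb R^i\times C(Z)$ that is singular exactly along its axis and has density at least $\theta(p)$ there. The link $Z$ is a point, a circle, or a closed Einstein manifold other than the unit sphere.

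A circle is impossible. The holonomy around the axis would have a fixed space of real dimension $4n-2$, and this space cannot be quaternionic. A point gives density $1/2$. An Einstein link of almost maximal volume is the unit sphere, by [An] and the rigidity of the round metric. Hence $\theta(p)\le1-\varepsilon_0$, where $\varepsilon_0>0$ depends only on $N$.

The set $\Sigma\cap\{\theta>1-\varepsilon_0\}$ is open in $\Sigma$ and is covered by the closed sets $\{\theta\le1-1/i\}$. If it were nonempty, Baire's theorem would give an admissible open set meeting it. This contradicts the previous paragraph. So $X$ itself is admissible.

Next, every blow-up of the form $\mathbb R^{2N-3}\times C(Z)$ is Euclidean. Otherwise the reduction above ends with a link that is a point, a circle or $\mathbb{RP}^2$. We have excluded the circle, and orientability excludes $\mathbb{RP}^2$. The space $X$ has no boundary, since $\dim\Sigma<2N-1$, and so its blow-ups have none [BNS, Theorems 1.4, 1.6]. This excludes the point, and proves the dimension bound.

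By compactness, there is now $\eta\in(0,1/2)$ with the following property. If $r\le\eta$ and $B(x,r)$ is $\eta r$-close to the ball about the vertex of a cone $\mathbb R^{2N-3}\times C(Z)$, then $\rho(x)\ge\eta r$. The points at which no ball of radius in $[r,\eta]$ is close to such a cone in this sense have volume at most $Cr^{4-\eta}$ [ABS, Theorem 2.4]. This gives the volume bound. ∎

The geometry of $M$ is bounded at scale $\rho$. Smoothing $\rho$ therefore gives cutoffs $\chi_r\in C_c^\infty(M)$, with values in $[0,1]$, such that
$$\chi_r=1\text{ on }\{\rho\ge r\},\qquad|\nabla\chi_r|\le C/r,\qquad|\Delta\chi_r|\le C/r^2 .$$
In particular, $\|\nabla\chi_r\|_2\to0$ as $r\to0$.

### 3.2. Holomorphic sections

From now on $M$ has the complex structure $K$. Choose a Hermitian line bundle $H$ on $M$ with a unitary connection of curvature $-i\omega_K$. It is holomorphic. Let $R_k$ be the space of bounded holomorphic sections of $H^k$. In this subsection, norms and operators on $H^k$ refer to the metric $kg$.

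**Lemma 3.2.** *With $C$ independent of $k$, every $s\in R_k$ satisfies*
$$\sup|s|+\sup|\nabla s|\le C\|s\|_2 .$$
*In particular, $\dim R_k\le Ck^N$. If $\Pi$ is the orthogonal projection onto $R_k$, then $\|u-\Pi u\|_2\le\|\bar\partial u\|_2$ for all $u\in C_c^\infty(M,H^k)$.*

*Proof.* Let $P_t$ be the heat semigroup of $X$. Its kernel is bounded for each $t>0$, uniformly in $k$, by [JLZ] and Bishop–Gromov. We first show that, for locally Lipschitz $w$ on $M$,
$$0\le w\le C'/\rho\ \text{ and }\ \Delta w\ge-aw\quad\Longrightarrow\quad\sup w\le Ce^a\|w\|_2. \tag{2}$$
Here $w\in L^2$ by Lemma 3.1. For $0\le f\in C_c^\infty(M)$, the function $P_tf$ is Lipschitz with bounded Laplacian. Test the inequality for $w$ against $\chi_rP_tf$. The terms containing derivatives of $\chi_r$ are $O(r^{-3}r^{7/2})$, so they tend to zero. Thus $e^{at}\int wP_tf$ is nondecreasing in $t$. Hence $w\le e^aP_1w$, which gives (2).

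Since $g$ is Ricci-flat, the Bochner–Kodaira formulas on $H^k$-valued $(0,p)$-forms give
$$2\Box=\nabla^*\nabla+2p-N,\qquad \langle\Box\beta,\beta\rangle\ge p\|\beta\|_2^2\quad(\beta\in C_c^\infty).$$
Take the Friedrichs extension of $\Box$ on sections. Its kernel contains $R_k$, because $\|\bar\partial(\chi_rs)\|_2\to0$ for $s\in R_k$. Kato's inequality $|e^{-t\nabla^*\nabla}u|\le P_t|u|$ shows that the spectrum is discrete and that eigensections are bounded. So the kernel equals $R_k$.

Let $\Box u=\nu u$ be an eigensection. Interior estimates at scale $\rho$ give $|\nabla u|\le C'/\rho$. The curvature of $H^k$ is parallel, so Bochner's formula gives $\Delta w\ge-(2\nu+C_N)w$ for both $w=|u|$ and $w=|\nabla u|$. By (2), $\nabla u$ is bounded. For $\nu=0$, (2) gives the asserted estimate. Integrating the resulting bound on the Bergman kernel bounds $\dim R_k$.

If $\nu>0$, then $\beta=\bar\partial u$ is nonzero and bounded, and $\Box\beta=\nu\beta$. Therefore
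$$\|\chi_r\beta\|_2^2\le\langle\Box(\chi_r\beta),\chi_r\beta\rangle=\nu\|\chi_r\beta\|_2^2+\tfrac12\int|\nabla\chi_r|^2|\beta|^2 .$$
Letting $r\to0$ gives $\nu\ge1$. This spectral gap is the last assertion. ∎

In particular, $|s|$ extends continuously to $X$ for every $s\in R_k$.

**Lemma 3.3.** *For distinct $p,p'\in X$ there are $k\geq1$ and $s\in R_k$ with $|s|(p)>|s|(p')$.*

*Proof.* Take a tangent cone $\mathcal C$ at $p$ along metrics $k_jg$, with $k_j$ integers. On its regular part, $\omega_K=i\partial\bar\partial(r^2/2)$, because $\operatorname{Hess}(r^2/2)=g$. Let $H_{\mathcal C}$ be the trivial bundle with a holomorphic frame $\mathbf e$ of norm $e^{-r^2/4}$.

Fix $\varepsilon>0$. The singular set of $\mathcal C$ has zero capacity by Lemma 3.1. So there is $\chi\in C_c^\infty(\mathcal C_{\rm reg})$ with
$$\|(1-\chi)\mathbf e\|_2+\|\nabla\chi\otimes\mathbf e\|_2<\varepsilon .$$
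Its support lies in the punctured cone $\mathcal C_0$ over a relatively compact smooth domain in the regular part of the link.

After passing to a subsequence and changing gauge, $H^{k_j}$ converges on $\mathcal C_0$ to $H_{\mathcal C}\otimes F$, with $F$ flat and unitary. The group $H_1(\mathcal C_0,\mathbb Z)$ is finitely generated, so suitable powers $F^a$ have holonomy arbitrarily close to trivial. Choose $a$ so that $F^a$ has a unit section $\tau$ near $\operatorname{supp}\chi$ with $|\nabla\tau|<\varepsilon$. Replacing $k_j$ by $ak_j$ and dilating the cone replaces $F$ by $F^a$.

Transplant $\chi\mathbf e\otimes\tau$ to $u_j\in C_c^\infty(M,H^{k_j})$, and put $s_j=\Pi u_j$. For large $j$ we have $\|s_j-u_j\|_2\le C\varepsilon$. Thus $|s_j|$ is $C\varepsilon$-close in $L^2$ to $e^{-d(p,\cdot)^2/4}$ on $B(p,1)$, and to $0$ on $B(p',1)$. Its Lipschitz constant is bounded independently of $j$ and $\varepsilon$. For small $\varepsilon$ it follows that $|s_j|(p)>1/2>|s_j|(p')$. ∎

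### 3.3. The variety $Y$

**Projective images.** By Lemma 3.3 and compactness, there is $k_0$ such that $R_k$ has no common zero on $X$ whenever $k_0\mid k$. A basis $(s_a)$ then defines a Lipschitz map $F_k:X\to\mathbb P^{\dim R_k-1}$, holomorphic on $M$, with
$$F_k^*\omega_{FS}=k\omega_K+i\partial\bar\partial\log\textstyle\sum|s_a|^2. \tag{3}$$
Both forms are bounded and the potential is Lipschitz. Stokes' theorem with the cutoffs $\chi_r$ therefore gives
$$\int_MF_k^*\omega_{FS}^N=k^N\int_M\omega_K^N. \tag{4}$$
So $F_k$ has generic rank $N$. The Zariski closure $Y_k$ of its image is irreducible. It has dimension $N$, because $\dim R_{ak}=O(a^N)$.

The compact set $F_k(\Sigma)$ has Hausdorff dimension at most $2N-4$. Its complement in $(Y_k)_{\rm reg}$ is therefore connected and dense. Over this complement, $F_k$ is proper and holomorphic, hence surjective by Remmert's theorem. Thus $F_k(X)=Y_k$.

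**Stabilization.** If $k\mid l$, the image of $\operatorname{Sym}^{l/k}R_k$ in $R_l$ has no common zero on $Y_l$. It defines a finite surjection $Y_l\to Y_k$. By (4), the degrees of the maps $Y_l\to Y_{k_0}$ are bounded. So the function fields of the $Y_{j!}$ stabilize. By finiteness of integral closure, the varieties themselves stabilize. Call the result $Y=Y_k$.

The map $F:X\to Y$ is injective. Indeed, if $F(p)=F(p')$, then in each sufficiently divisible degree there is $c>0$ with $|s|(p')=c|s|(p)$ for all sections $s$. Powers of the sections given by Lemma 3.3 for $(p,p')$ and $(p',p)$ exclude this when $p\ne p'$. So $F$ is a homeomorphism.

The variety $Y$ is normal. To see this, lift $F|_M$ to the normalization $\nu:Y^\nu\to Y$. Sections of a very ample bundle $\nu^*\mathcal O(a)$ pull back to elements of $R_{ak}$ with no common zero on $X$. They define a morphism $Y=Y_{ak}\to Y^\nu$ inverse to $\nu$. It follows that $F$ embeds $M$ as an open subset of $Y_{\rm reg}$.

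**Singularities.** Holomorphic and plurisubharmonic functions extend across closed sets of zero $(2N-2)$-dimensional measure [Sh]. So $\sigma_K$ extends to $Y_{\rm reg}$. Its top power has no zeros there, because $F(\Sigma)$ contains no divisor. Since $\int|\sigma_K^n|^2<\infty$, the variety $Y$ has canonical singularities and trivial canonical bundle. By [KS], $\sigma_K$ extends to a resolution.

By (3), $\omega_K$ extends to a positive current with continuous potentials. It dominates a multiple of $\omega_{FS}$ because $F$ is Lipschitz. By (4), its Monge–Ampère measure has no mass outside $M$. It is therefore the Ricci-flat current of [EGZ], and is smooth on $Y_{\rm reg}$.

Removing a closed set of real codimension at least four does not change Riemannian distances. So every point of $Y_{\rm reg}$ is metrically regular in $X$. Theorem 2.1 now gives $Y_{\rm reg}=F(M)$.

**Cohomology.** Restricting to $M$ shows that $c_1(\mathcal O_Y(1))=kh$ and $[\sigma_K]=\alpha+i\operatorname{Re}[\sigma]$. By the exponential sequence, $h$ is the class of an ample line bundle. Since $b_1(Y)=0$ and $Y$ has rational singularities, $H^1(Y,\mathcal O_Y)=0$.

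The Fujiki relation holds on $Y$, because it is topological. The Hodge–Riemann relations then show that $q$ is positive on a subspace of dimension $2h^{2,0}(Y)+1$. Hence $h^{2,0}(Y)=1$. This proves Theorem C. ∎

## 4. Flat cylinders in singular Ricci-flat varieties

Let $G=\mathbb C^N/2\pi i\mathbb Z^N$, with coordinates $w_i$ and Euclidean form $\omega_E$.

**Proposition 4.1.** *Let $(Y_j,H_j)$ be normal polarized varieties of dimension $N$ and fixed degree, and let $\lambda_j\to\infty$. Assume the following, with $C$ independent of $j$.*

1. *The current $\omega_j\in2\pi c_1(H_j)$ has bounded potentials, dominates a Kähler form, and is a Ricci-flat Kähler metric on $(Y_j)_{\rm reg}$.*
2. *There are $s_0,\dots,s_N\in H^0(Y_j,H_j)$ such that $w_i=\log(s_0/s_i)$ identify an open set $U_j\subset (Y_j)_{\rm reg}$ with $\{w\in G:\lambda_j<\operatorname{Re}w_i<2\lambda_j\text{ for all }i\}$.*
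3. *On $U_j$ we have $C^{-1}\omega_E^N\le(\lambda_j\omega_j)^N\le C\omega_E^N$.*

*Then, after passing to a subsequence, suitable real translates of $\lambda_j\omega_j$ converge in $C^\infty_{\rm loc}(G)$ to a Kähler form with constant coefficients.*

*Given functions $a_j\ge0$ with $\int a_j\omega_j^N\le C$, the translations can be chosen so that the translates of $a_j$ are also bounded in $L^1(\{|\operatorname{Re}w|<1\},\omega_E^N)$.*

No uniformity is assumed in hypothesis 1. For smooth fibres, flat cylinder limits are obtained in [OAI] through Ricci limit spaces. Step 1 below follows [LT, OAI], and the remaining steps use a different argument.

*Proof.* Drop the index $j$. Put $\hat\omega=\lambda\omega$ and $E=\sum_i|dw_i|^2_{\hat\omega}$.

**Step 1: integral bounds.** Choose a smooth semipositive form on $\mathbb P^1$ of mass $O(\lambda)$ that dominates $i\,dw\wedge d\bar w$ on the annulus $\lambda<\operatorname{Re}w<2\lambda$. Resolve $Y$ and the maps $s_0/s_i$ to $\mathbb P^1$, and let $\vartheta$ be the sum of the pullbacks of this form.

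Each pullback of $\mathcal O(1)$ is nef, and subtracting it from the pullback of $H$ leaves an effective class. Hence $\int\vartheta^a\wedge\hat\omega^{N-a}\le C\lambda^N$ for all $a$. Taking $a=1$ and $a=N-1$ gives
$$\int_U\big(E+\operatorname{tr}_{\omega_E}\hat\omega\big)\,\omega_E^N\le C\lambda^N. \tag{5}$$

**Step 2: an envelope.** Let $s=s_0\cdots s_N$ and $Y^\circ=Y_{\rm reg}\setminus\{s=0\}$. Put $\psi=\log|s|^2$, using the metric on $H$ with curvature form $\omega$. Then $\psi$ is $(N+1)\omega$-plurisubharmonic (psh), and $i\partial\bar\partial\psi=-(N+1)\omega$ on $Y^\circ$.

The forms $dw_i$ are holomorphic on $Y^\circ$ and the metric is Ricci-flat. Bochner's formula therefore gives $\Delta\log E\ge0$ wherever $E>0$. Since $\omega$ dominates a Kähler form, $E\le C_j|s|^{-2}$ for a constant $C_j$ that may depend on $j$.

Fix a smooth convex nondecreasing function $\gamma$, zero on $(-\infty,0]$, with $t-1\le\gamma(t)\le\max(t,0)$. For constants $A,E_0$ to be chosen, put $f=-\gamma(\log(E/E_0))$. On $Y^\circ$, the function $f$ is smooth, $f\le0$, $\Delta f\le0$, and $f-\psi$ is bounded below. Define
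$$\Phi=\big(\sup\{u:\ u\text{ is }A\omega\text{-psh on }Y,\ u\le f-\psi\text{ on }Y^\circ\}\big)^*,$$
where $*$ denotes upper semicontinuous regularization.

The competitors include a constant, and they are uniformly bounded above by compactness of normalized quasi-psh functions. So $\Phi$ is bounded. Its Monge–Ampère measure therefore has total mass $A^N\int\omega^N$ and does not charge $Y\setminus Y^\circ$. By balayage, it is carried by the contact set $D=\{\Phi=f-\psi\}\subset Y^\circ$.

On $D$, this measure equals that of the obstacle:
$$\mathbf 1_D\,(A\omega+i\partial\bar\partial\Phi)^N=\mathbf 1_D\,\big((A+N+1)\omega+i\partial\bar\partial f\big)^N .$$
This is the theorem of [DT] for smooth obstacles on compact Kähler manifolds. To apply it, pass to a resolution and to a smooth reference form, and patch the obstacle with a large constant outside a given compact subset of $Y^\circ$.

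At points of $D$ the form in parentheses on the right is semipositive, and its trace is at most $N(A+N+1)$. The arithmetic–geometric mean inequality gives
$$\int_D\omega^N\ge\Big(\frac A{A+N+1}\Big)^N\int_Y\omega^N. \tag{6}$$

The function $\Psi=\Phi+\psi$ is $(A+N+1)\omega$-psh and satisfies
$$\Psi\le0,\qquad E\le E_0e^{1-\Psi},\qquad\Psi=0\ \text{ on }D\cap\{E\le E_0\}. \tag{7}$$
Given $\delta>0$, (5) and (6) let us choose $A$ and $E_0$, independently of $j$, so that $U\cap\{\Psi\ne0\}$ has Euclidean volume at most $\delta\lambda^N$.

**Step 3: higher integrability.** Put $R=\lambda^{1/4}$ and lift to $\mathbb C^N$. Average over centres $x\in(5\lambda/4,7\lambda/4)^N$ and apply Chebyshev's inequality. If $\delta$ is small enough, we find $x$ such that:

- the mean of $\operatorname{tr}_{\omega_E}\hat\omega$ on $B(x,4R)$ is at most $C$;
- $\Psi=0$ on at least half of $B(x,R/4)$;
- the integral of $a_j$ over $\{|\operatorname{Re}w-x|<1\}\subset G$ is at most $C$.

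Use the coordinates $\zeta=(w-x)/R$ and the form $\omega'=R^{-2}\hat\omega$. This form has bounded mass on $B_4$. So $\omega'=i\partial\bar\partial\varphi$ on $B_3$, with $\varphi\le0$ and $\|\varphi\|_{L^1}\le C$.

Put $\varepsilon=(A+N+1)R^2/\lambda$, which tends to $0$. Then $u=\Psi+\varepsilon\varphi\le0$ is psh on $B_3$, and $u(\zeta_0)\ge-C\varepsilon$ at some $\zeta_0\in B_{1/4}$.

If a nonpositive psh function on a ball exceeds $-1$ at the centre, the exponential of its negative has uniformly bounded mean on the concentric ball of half the radius [Hö, Theorem 4.4.5]. Apply this to $6Nu$ on $B(\zeta_0,5/2)$. Since $\Psi\ge u$, (7) gives, for large $j$,
$$\int_{B_1}E^{6N}\le C .$$

**Step 4: pointwise bounds.** Let $v=\log E+\log(1-|\zeta|^2)$ on $B_1$. On $\{v>0\}$ we have
$$\Delta_{\omega'}v\ge-CE(1-|\zeta|^2)^{-2}\ge-CE^3 .$$
The operator $\Delta_{\omega'}$ has no lower-order terms. By hypothesis 3, the determinant of its coefficient matrix is comparable to $1$. The Aleksandrov–Bakelman–Pucci estimate gives $\sup v\le C\|E^3\|_{L^{2N}}\le C$.

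So $E\le C$ on $B_{1/2}$. Together with hypothesis 3, this makes $\omega'$ uniformly equivalent to the Euclidean metric there. The interior estimates for Ricci-flat Kähler metrics [SW] bound all its derivatives on $B_{1/4}$. In the coordinates $w$, the derivatives of $\hat\omega$ of order $k$ are thus $O(R^{-k})$ on $B(x,R/4)$. Since $R\to\infty$, the proposition follows. ∎

## 5. Three lemmas

### 5.1. Nefness

Let $0\ne\ell\in\Lambda$ be isotropic. Identify $\bigwedge^2\Lambda_{\mathbb R}$ with $\mathfrak{so}(q)$ by $(a\wedge b)x=q(a,x)b-q(b,x)a$. Call a positive plane $P\subset\ell^\perp$ *$\ell$-generic* if the smallest rationally defined subspace containing $\bigwedge^2P$ contains $\ell\wedge w$ for some $0\ne w\in P$.

Almost every positive plane in $\ell^\perp$ is $\ell$-generic. Indeed, outside countably many proper real analytic subsets, this subspace contains $\bigwedge^2P'$ for all nearby $P'\subset\ell^\perp$. If $P=\langle u,w\rangle$, take $P'=\langle u+\varepsilon\ell,w\rangle$.

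**Lemma 5.1.** *Suppose the period plane of $X$ is $\ell$-generic, and $\alpha$ is a Kähler class with $q(\alpha,\ell)>0$. Then $\alpha+m\ell$ is Kähler for all $m\ge0$. In particular, $\ell$ is nef. Moreover, $X$ is not projective.*

*Proof.* Let $Z\subset X$ be a subvariety of dimension $d>0$, and put $p_Z(a)=\int_Za^d$. This polynomial is rational, and it is invariant under rotations of $P$ for reasons of Hodge type. Its stabilizer in $\mathfrak{so}(q)$ is rationally defined, so it contains $\ell\wedge w$. Now
$$\exp(t\,\ell\wedge w)(\alpha+m\ell)=\alpha+tq(\ell,\alpha)w+\big(m-\tfrac12t^2q(\ell,\alpha)q(w)\big)\ell .$$
Choose $t$ so that the last term vanishes. For some multiple $\sigma'$ of $\sigma$, we get
$$p_Z(\alpha+m\ell)=p_Z(\alpha+\sigma'+\bar\sigma')=\sum_i\frac{d!}{(d-2i)!\,i!^2}\int_Z\alpha^{d-2i}(\sigma'\bar\sigma')^i>0 .$$
On a normal compact Kähler space, a nef class with positive top power on every subvariety is Kähler [DHP, Theorems 2.29, 2.36]. So the ray $\alpha+m\ell$ never leaves the Kähler cone.

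A rational $(1,1)$-class is killed by $\bigwedge^2P$, hence by $\ell\wedge w$. It is therefore orthogonal to $\ell$ and cannot be ample. ∎

### 5.2. Stability of Lagrangian tori

The next lemma is a local form of a theorem of Voisin [Vo]. The proof uses McLean's deformation operator [Mc].

**Lemma 5.2.** *Let $T$ be a Lagrangian complex torus in a holomorphic symplectic manifold $(W,I_0,\sigma_0)$ of dimension $2n$. Let $(I',\sigma')$ be a holomorphic symplectic structure near $T$ that admits a Kähler metric. Suppose that it is sufficiently $C^\infty$-close to $(I_0,\sigma_0)$ and that $\sigma'|_T$ is exact. Then a nonempty open set is covered by complex tori, isotopic to $T$, that are Lagrangian for $(I',\sigma')$.*

*Proof.* Fix a flat Kähler form $\omega_T$ on $T$. Identify a normal field $\xi$ with the real $1$-form $a=\operatorname{Im}(\iota_\xi\sigma_0)|_T$. Let $F_a:T\to W$ be its graph in a tubular neighbourhood. The form $\tau=F_a^*\sigma'$ is exact. Consider the equations
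$$\operatorname{Im}\tau=0,\qquad\operatorname{Re}\tau\wedge\omega_T^{n-1}=0. \tag{8}$$

For $\sigma'=\sigma_0$, their linearization at $a=0$ is $(da,d^*a)$, up to a constant factor in the second entry. In Hölder spaces, this operator maps onto pairs consisting of an exact $2$-form and a function of mean zero. Its kernel is the space of parallel $1$-forms. The implicit function theorem gives a family of small solutions of (8), parametrized by a ball in this kernel. Parallel forms trivialize the normal bundle, so the graphs cover an open set.

We claim that $\tau=0$ for these solutions. For $n=1$ this is (8), so let $n\ge2$. Write $dF_a=A'+A''$, with $A'$ complex linear and $A''$ antilinear for $I_0|_T$ and $I'$. Write $A''=A'B+Q$, where $Q$ has image orthogonal to that of $A'$. Then $|B|,|Q|\le\varepsilon$, with $\varepsilon$ as small as we like.

We have $\tau^{2,0}=A'^*\sigma'$. The component $\tau^{1,1}$ corresponds to the sesquilinear form
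$$\sigma'(A'u,A''u')=\tau^{2,0}(u,Bu')+\sigma'(A'u,Qu').$$
The image of $A'$ is almost Lagrangian, so $\sigma'$ pairs it with its orthogonal complement in a uniformly nondegenerate way. Hence $|Q|\le C|\tau|$. Expanding $\tau^{0,2}=(A'B+Q)^*\sigma'$ now gives $|\tau^{0,2}|\le C\varepsilon|\tau|$.

Since $\tau$ is real, primitive and exact,
$$0=\int_T\tau^2\wedge\omega_T^{n-2}=c\int_T\big(2|\tau^{0,2}|^2-|\tau^{1,1}|^2\big)\omega_T^n,\qquad c>0 .$$
This forces $\tau=0$.

A real $2n$-plane on which $\sigma'$ vanishes is complex, because its complex span is isotropic. So the graphs are complex Lagrangian submanifolds. They are Kähler and diffeomorphic to a torus, so their Albanese maps are isomorphisms. ∎

### 5.3. From curves to sections

The next argument follows ideas of [COP] and [GLR].

**Lemma 5.3.** *Let $X$ and $L$ be as in Theorem A. Suppose that $X$ is not projective and that compact curves cover a nonempty open subset of $X$. Then $\kappa(L)\ge n$.*

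*Proof.* A Kähler Moishezon space with rational singularities is projective [Na1], so $X$ is not Moishezon. Run the minimal model program over $X$ from a projective resolution [DHP, Theorem 1.4]. It gives a crepant Kähler model on which every Weil divisor is $\mathbb Q$-Cartier. This model is primitive symplectic and not projective, and we replace $X$ by it.

The cycle space of $X$ has countably many irreducible components, all compact [Fk]. So there is a compact covering family of generically irreducible curves. By Campana [Ca], there is an almost holomorphic fibration $X\dashrightarrow Q$ whose very general fibres are the classes of points joined by chains of these curves. Thus $\dim Q<2n$. Also $\dim Q>0$, because a compact Kähler variety connected by chains of curves is Moishezon [Ca].

We may take $Q$ to be a Kähler manifold. A holomorphic $2$-form on $Q$ pulls back to a degenerate multiple of $\sigma$, so it vanishes. Hence $Q$ is projective.

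Let $\mu:W\to X$ and $f:W\to Q$ resolve the map. Let $A$ be a general very ample divisor on $Q$, and put $D=\mu_*f^*A$. The divisor $\mu^*D-f^*A$ is exceptional, so
$$D^2(\sigma\bar\sigma)^{n-1}=\mu^*D\cdot f^*A\cdot\mu^*(\sigma\bar\sigma)^{n-1}\ge0 .$$
Thus $q(D)\ge0$.

By the projectivity criterion, $q$ is negative semidefinite on rational $(1,1)$-classes. So $D$ and $L$ are isotropic and orthogonal. Since $H^{1,1}$ is Lorentzian, they are positively proportional. As $H^1(\mathcal O_X)=0$, we get $D\sim_{\mathbb Q}cL$ with $c>0$. Therefore $\kappa(L)\ge\dim Q$.

The fibration is almost holomorphic, so $\mu^*D$ misses a general fibre of $f$. Hence $f^*A'-\mu^*D$ is effective for some ample $A'$. Both $f^*A'$ and $\mu^*D$ are nef. For a Kähler class $\alpha$, (1) gives
$$(f^*A')^n(\mu^*\alpha)^n\ge D^n\alpha^n>0 .$$
So $\dim Q\ge n$. ∎

## 6. Construction of Lagrangian tori

**Proposition 6.1.** *Let $\ell,v,h\in\Lambda$ be mutually orthogonal, with $q(\ell)=0$ and $q(v),q(h)>0$. Suppose that $\ell$ pairs positively with Kähler classes, and that $X$ has period plane $P=\langle v+c\ell,h\rangle$ with $c$ irrational. Then a nonempty open subset of $X$ is covered by Lagrangian complex tori $T\subset M$ with $\ell|_T=0$.*

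*Proof.* The plane $P$ is $\ell$-generic, because a rationally defined subspace containing $v\wedge h+c\,\ell\wedge h$ contains $\ell\wedge h$. Scale $\sigma$ so that $\operatorname{Im}[\sigma]=2\pi h$. Then $\operatorname{Re}[\sigma]$ is a nonzero multiple of $v+c\ell$.

**Step 1: collapse and rotate.** Choose a rational vector $u\in h^\perp$ close to a Kähler class. Its projection $\alpha$ to $P^\perp$ is Kähler. The rational space $V=\langle u,v,\ell\rangle\subset h^\perp$ has signature $(2,1)$, and $\alpha\in V_{\mathbb R}$.

For $m\in\mathbb N$, let $\alpha_m$ be the positive multiple of $\alpha+m\ell$ with $q(\alpha_m)=q(2\pi h)$. It is Kähler by Lemma 5.1, and
$$q(\ell,\alpha_m)=O(m^{-1/2}),\qquad q(\alpha,\alpha_m)=O(m^{1/2}). \tag{9}$$
Theorem C gives polarized varieties $(Y_m,h)$ with periods $\alpha_m+i\operatorname{Re}[\sigma]\in V_{\mathbb C}$.

Let $\mathcal D$ be the period domain of $h^\perp$, and let $\Gamma=O(\Lambda\cap h^\perp)$. The periods of the $Y_m$ lie on the modular curve $B\subset\Gamma\backslash\mathcal D$ defined by $V$. By (9), the Hodge norm of the nonzero integral vector $\ell$ tends to zero. So these periods leave every compact set.

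**Step 2: the $Y_m$ lie over one algebraic curve.** The $Y_m$ have canonical singularities, trivial canonical bundle and fixed degree $h^N$. A fixed multiple of the polarization is very ample [Ko, Theorem 1.1, Lemma 1.2]. So their Hilbert points lie in a scheme of finite type.

Let $S$ be a minimal Zariski closed subset containing the Hilbert point of $Y_m$ for infinitely many $m$. It is irreducible, and shrinking it loses only finitely many of these $m$. We may therefore assume that $S$ is smooth, that the family is topologically locally trivial, and that it has a simultaneous resolution.

We may also assume that all fibres are primitive symplectic. Indeed, having canonical singularities and trivial canonical bundle is constructible, the Hodge numbers of the resolutions are constant, and $\sigma^n\ne0$ is an open condition. The period map is algebraic [Bo], so it is a nonconstant morphism $\mathcal P:S\to B$.

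We claim that the polarized variety is constant along each connected component of a fibre of $\mathcal P$. Let $Y$ be a member of the family, and let $Y'\to Y$ be a $\mathbb Q$-factorial terminalization. By [Na2, Main Theorem and Theorem 1], all deformations of $Y'$ are locally trivial. Moreover, there is a finite surjection $\operatorname{Def}(Y')\to\operatorname{Def}(Y)$ under which corresponding fibres are bimeromorphic.

The smallest rational sub-Hodge structure of $H^2$ containing $H^{2,0}$ is a bimeromorphic invariant. By local Torelli, it is isomorphic to that of $Y$ at only countably many points of $\operatorname{Def}(Y')$, because there are only countably many rational linear maps. So the local classifying map from the fibre of $\mathcal P$ to $\operatorname{Def}(Y)$ has countable image, and is locally constant. The polarization is then constant too, since $H^1(\mathcal O_Y)=0$. This proves the claim.

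Choose a curve $C\subset S$ that dominates the normalization of $B$ in the function field of $S$. It meets every connected component of all but finitely many fibres of $\mathcal P$. So, along a subsequence $m_j$, we have polarized isomorphisms $Y_{m_j}\cong Y_{t_j}$ with $t_j\in C$. After normalizing $C$, we may assume that $t_j$ tends to a puncture, with local coordinate $t$.

**Step 3: the degeneration is maximal.** After a finite base change, the local monodromy is $\exp\mathsf N$ with $\mathsf N$ nilpotent. We have $\mathsf N\ne0$, because the periods leave every compact set.

For a suitable marking, the lifted period map takes values in the conic in $\mathbb P(V_{\mathbb C})$ and is nonconstant. So $\mathsf N$ preserves $V$, and it vanishes on the definite complement of $V$ in $h^\perp$. A nonzero nilpotent element of $\mathfrak{so}(2,1)$ has nonzero square.

The nilpotent orbit theorem [Sc] now gives holomorphically varying symplectic forms $\sigma_t$ with $q(\sigma_t,\bar\sigma_t)\asymp|\log|t||^2$. By the Fujiki relation,
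$$\int_{Y_t}|\sigma_t^n|^2\asymp|\log|t||^N. \tag{10}$$

Take a log resolution of the family that is an isomorphism over the regular loci of the general fibres. After a further base change, it has a projective semistable model $\pi:\mathcal Z\to\bar C$ [KM, Theorem 7.17]. The central fibre $Z_0$ is reduced, and its union with the horizontal exceptional divisor has simple normal crossings.

Let $\Omega$ generate $\pi_*K_{\mathcal Z/\bar C}$ at $0$. It does not vanish identically on $Z_0$. Near a point where $t=z_0\cdots z_a$, we have
$$\Omega_t=\phi\,\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_a}{z_a}\wedge dz_{a+1}\wedge\dots\wedge dz_N,$$
with $\phi$ holomorphic. So $\int|\Omega_t|^2$ is bounded below and is $O(|\log|t||^N)$. It is $O(|\log|t||^{N-1})$ if $\phi$ vanishes at every point with $a=N$.

By these bounds and (10), the function $\sigma_t^n/\Omega_t$ of $t$ is bounded away from zero and grows at most like a power of $|\log|t||$. It therefore extends to a unit at $0$. Hence there is a point with $a=N$ at which $\phi\ne0$. By the normal crossings condition, the horizontal exceptional divisor avoids this point.

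At this point, take $z_1,\dots,z_N$ to be rational functions. For a fixed $k$ we can write $z_i=s_i/s_0$ on $Y_t$, with $s_i$ sections of a line bundle of class $kh$. Put $\lambda=|\log|t||/4N$ and $w_i=-\log z_i$.

On the region $\lambda<\operatorname{Re}w_i<2\lambda$ we have $|z_0|\le|t|^{1/2}$. So for small $t$ this region lies in the chart and embeds in $(Y_t)_{\rm reg}$. The Ricci-flat volume form is proportional to $|\Omega_t|^2$ and has fixed total mass. By (10), the varieties $Y_{m_j}$ with $\omega_j=k\omega_K$ satisfy all the hypotheses of Proposition 4.1.

**Step 4: the torus.** By Theorem C, the sets $U_j$ are open subsets of $M$. Let $T=\{\operatorname{Re}w=0\}\subset G$. Restriction to a translate of $T$ in $U_j$ defines a map
$$r_j:H^2(X,\mathbb R)\to H^2(T,\mathbb R).$$
It preserves integral classes and does not depend on the translate.

Choose $0<\varepsilon_j\le1/m_j$ with $\varepsilon_jr_j(\alpha)\to0$. By Lemma 5.1, there is a Kähler form $\beta_j$ on $X$ in the class $\ell+\varepsilon_j\alpha$. Let $a_j=\operatorname{tr}_{\omega_I}\beta_j$, where $\omega_I\in\alpha_{m_j}$. Its integral is a fixed multiple of $q(\ell+\varepsilon_j\alpha,\alpha_{m_j})$, which is bounded by (9).

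Apply Proposition 4.1 with these functions, and translate. The rescaled metrics converge to a flat metric on $G$. The tensors $I$ and $k\lambda_j\sigma$ are parallel and have constant norm for these metrics. So a subsequence converges smoothly to a constant holomorphic symplectic structure $(I_0,\sigma_0)$ on $G$. In particular, $r_j(h)$ and $r_j(v+c\ell)$ are $O(1/\lambda_j)$.

On $\{|\operatorname{Re}w|<1\}$ we have $|\beta_j|_{\omega_E}\le Ca_j/\lambda_j$. Averaging the periods of $\beta_j$ over translates of the coordinate $2$-tori gives $r_j(\ell+\varepsilon_j\alpha)=O(1/\lambda_j)$. Hence $r_j(\ell)\to0$.

The integral classes $r_j(\ell)$, $r_j(v)$ and $r_j(h)$ thus tend to zero, so they vanish for large $j$. Consequently $\sigma|_T$ is exact. The limit $\sigma_0|_T$ is exact and constant, hence zero. So $T$ is a Lagrangian complex torus for $(I_0,\sigma_0)$. Lemma 5.2, applied to $(I,k\lambda_j\sigma)$ for one large $j$, finishes the proof. ∎

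## 7. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Put $\ell=c_1(L)$. Let $(X_s,L_s)$, for $s$ in a small ball $\Delta$, be the universal locally trivial deformation of $(X,L)$. The period map identifies $\Delta$ with an open set of positive planes in $\ell^\perp$ [BL]. We first note:

$(*)$ *If the period of $X_s$ is $\ell$-generic, and Lagrangian tori in its regular locus cover a nonempty open set, then $L_s$ is semiample and $\kappa(L_s)=n$.*

Indeed, for such a torus $T$, the image of $H^2(X_s,\mathbb R)$ in $H^2(T,\mathbb R)$ is rationally defined, has type $(1,1)$, and contains a Kähler class. So $T$ is projective and is covered by curves. Lemmas 5.1 and 5.3, with the semiampleness criterion of §2, give $(*)$.

Planes of the form in Proposition 6.1 are dense among positive planes in $\ell^\perp$. Choose $s_0\in\Delta$ with such a period. By Proposition 6.1 and $(*)$, the bundle $L_{s_0}$ defines a fibration with $n$-dimensional base.

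The tori from Proposition 6.1 satisfy $\ell|_T=0$, so the fibration contracts them. They cover an open set, so one of them, $T$, is a general fibre. By (1), $\int_Ta^n$ is a positive multiple of $q(\ell,a)^n$.

Let $a\in\ell^\perp$ be a real $(1,1)$-class, and let $\alpha$ be Kähler. Then $\int_T(\alpha+ta)^n$ is independent of $t$, so $a|_T=0$ by the Hodge index theorem. The period plane also restricts to zero. Hence all of $\ell^\perp$ restricts to zero on $T$.

The family is smooth near $T$, so we can trivialize it differentiably there. Since $[\sigma_s]\in\ell^\perp\otimes\mathbb C$, the form $\sigma_s|_T$ is exact for all $s$ near $s_0$. Lemma 5.2 and $(*)$ give $\kappa(L_s)=n$ for almost every such $s$.

For each $k$, the function $s\mapsto h^0(X_s,L_s^k)$ takes its minimum on $\Delta$ outside a proper analytic subset. Choose $s$ outside all these subsets with $\kappa(L_s)=n$. Then
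$$h^0(X,L^k)\ge h^0(X_s,L_s^k)\quad\text{for all }k\ge1 .$$
So $\kappa(L)\ge n$, and $L$ is semiample.

The base of the associated fibration has dimension $n$. For $n\ge2$, (1) gives $\ell^n\sigma\bar\sigma\alpha^{n-2}=0$, so $\sigma$ vanishes on the general fibre. For $n=1$ this vanishing is automatic. ∎

*Proof of Corollary B.* (1) Let $L$ be nef. If $q(L)>0$, then $X$ is projective and $L$ is big, so the base point free theorem applies. If $c_1(L)=0$ in real cohomology, then $L$ is torsion. The remaining case is Theorem A.

(2) If $b_2\ge5$, Meyer's theorem gives a rational isotropic line, and such lines are then dense among all real isotropic lines. The space $H^{1,1}(X,\mathbb R)$ contains an isotropic line. So some small locally trivial deformation of $X$ has an $\ell$-generic period for a nonzero integral isotropic class $\ell$.

By Lemma 5.1, one of $\pm\ell$ is nef on this deformation. By Theorem A, the deformation has a Lagrangian fibration. Finiteness follows from [EFGMS, Theorem B]. ∎
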